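# A converse to the Lefschetz trace formula for fundamental groups of curves over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which profinite groups are geometrically pro-Σ fundamental groups of affine hyperbolic curves over finite fields, and which are geometrically pro-Σ Galois groups of global function fields. Here Σ is any cofinite set of primes not containing the characteristic. An automorphism of a punctured surface group which raises the boundary loops to the $q$-th power is a Frobenius automorphism if and only if all its Lefschetz numbers are non-negative integers.

§0. Introduction

Part I.
§1. Lefschetz Numbers and $L$-Functions
§2. Locality of the Determinant

Part II.
§3. Constructing the Constant Field
§4. Constructing Linear Systems
§5. Constructing the Function Field
§6. The Main Theorems

## §0. Introduction

Let $\Sigma$ be a set of prime numbers with finite complement $\Sigma'$, and put $\hat{\mathbb Z}^\Sigma=\prod_{\ell\in\Sigma}\mathbb Z_\ell$. Let $U$ be a hyperbolic curve over a finite field whose characteristic lies in $\Sigma'$. Replacing the geometric part of $\pi_1(U)$ by its maximal pro-$\Sigma$ quotient gives an exact sequence
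$$1\to\Delta_U\to\Pi_U\xrightarrow{\deg}\hat{\mathbb Z}\to1,$$
in which the arithmetic Frobenius has degree $1$. The same construction attaches a group $G_K^{(\Sigma)}$ to a global function field $K$. The following theorem builds on [Uchida], [Tamagawa] and [Mochizuki].

**Theorem A (Saïdi–Tamagawa).** *Let $U,V$ be hyperbolic curves as above. Every isomorphism $\Pi_U\simeq\Pi_V$ is induced by a unique isomorphism between the corresponding profinite étale coverings $\tilde U\to U$ and $\tilde V\to V$.*

This is proved in [Saïdi-Tamagawa1] when $\Sigma'$ consists of the characteristic, and in [Saïdi-Tamagawa3] in general. The birational counterpart is in [Saïdi-Tamagawa2].

The introductions of [Saïdi-Tamagawa1] and [Saïdi-Tamagawa2] single out a further problem as essential to the programme of [Grothendieck]: to describe the image of the fundamental group functor. This is their reason for passing to pro-$\Sigma$ quotients, since $\Delta_U$ is an explicit group.

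**Question.** Which profinite groups are of the form $\Pi_U$? Which are of the form $G_K^{(\Sigma)}$?

For abelian varieties up to isogeny, the corresponding question is answered by the Honda–Tate theorem [Tate2]. We know of no published answer for hyperbolic curves or function fields. We give one for affine curves and for function fields.

Let $q>1$ be an integer with no prime factor in $\Sigma$. Let $r\ge1$ and $2g-2+r>0$, and let $\Delta$ be the pro-$\Sigma$ completion of
$$\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_r\mid \textstyle\prod[a_i,b_i]\prod c_j\rangle .$$
Its *inertia groups* are the conjugates of the closed subgroups $\langle c_j\rangle$. A *$q$-extension of type $(g,r)$* is an exact sequence
$$1\to\Delta\to\Pi\xrightarrow{\deg}\hat{\mathbb Z}\to1$$
in which an element of degree $1$ conjugates each $c_j$ to a $\Delta$-conjugate of $c_{j'}^{\,q}$, for some permutation $j\mapsto j'$.

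For an open subgroup $H\subset\Pi$ with $\deg H=d\hat{\mathbb Z}$, $d>0$, put $\Delta_H=H\cap\Delta$ and $q_H=q^d$, and choose $\varphi_H\in H$ of degree $d$. The *Lefschetz number* of $H$ is
$$\lambda(H)=q_H\bigl(1-\operatorname{tr}(\varphi_H^{-1}\mid\Delta_H^{\rm ab})\bigr)\in\hat{\mathbb Z}^\Sigma .$$
We call $\Pi$ *positive* if every $\lambda(H)$ is a non-negative rational integer. If $\Pi=\Pi_U$, the trace formula says that $\lambda(H)$ is the number of rational points of the covering defined by $H$. Our main result is the converse.

**Theorem B (The Image of the Fundamental Group Functor).** *A $q$-extension $\Pi$ of type $(g,r)$ is positive if and only if $q$ is a prime power and there are a curve $U$ of type $(g,r)$ over $\mathbb F_q$ and an isomorphism $\Pi_U\simeq\Pi$ preserving degrees and inertia groups.*

The curve is unique as a scheme by Theorem A. Neither the Riemann hypothesis nor any form of the Riemann–Roch theorem is assumed. Both follow from positivity.

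**Theorem C (The Image of the Galois Group Functor).** *A profinite group is isomorphic to $G_K^{(\Sigma)}$, for a global function field $K$ with $q$ constants, if and only if it is the limit of a sequence $\Pi_1\leftarrow\Pi_2\leftarrow\cdots$ of positive $q$-extensions such that:*

(i) *each transition map is surjective, preserves degrees, and has kernel topologically generated by inertia groups;*

(ii) *for each $n\ge1$, the subgroup $\deg^{-1}(n\hat{\mathbb Z})$ of $\Pi_i$ has Lefschetz number $0$ for large $i$.*

**Note.** The proof needs a cusp and needs $\Sigma'$ to be finite. We do not prove the analogue of Theorem B for proper curves or for $\Sigma=\{\ell\}$.

*Strategy of Proof.*

*Step 1.* We attach $L$-functions to representations of open subgroups. Their leading coefficients define an $\ell$-adic measure, invariant under a group of power maps. This group acts freely away from inertia, so the measure vanishes there. It follows that the leading coefficients are products of local factors at the cusps.

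*Step 2.* Positivity makes the resulting "Jacobi sums" integral. They are then the Fourier coefficients of the collinearity relation of a projective space, and this gives a finite field.

*Step 3.* The functional equations become a Poisson formula over this field. It forces the "values at the cusps of the sections of a line bundle" to fill a bounded union of vector spaces.

*Step 4.* Inclusions between these spaces define functions on the "rational points". They generate a function field, whose genus is at most the expected one.

*Step 5.* These fields realize the finite quotients of $\Pi$. A comparison of ranks gives $\Pi\simeq\Pi_U$.

Several ideas come from elsewhere. Lefschetz numbers of open subgroups were used to detect rational points in [Tamagawa]. Lemma 2.1 is a version without weight conditions of the characterization of inertia in [Nakamura]. The invariance in Step 1 is the multiplier argument from difference sets (cf. [Turyn]). The passage from algebras to projective geometries is in the spirit of [Lyndon] and [Connes-Consani]. Step 3 reverses the computation of [Tate1], much as [Córdoba] recovers a lattice from a Poisson formula. Lemma 4.2 is a weak form of a theorem of [Govaerts-Storme].

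Part I contains Step 1, and Part II the remaining steps.

# Part I

In §§1–5, $\Pi$ is a positive $q$-extension. We write $\langle\gamma\rangle$ for the closed subgroup generated by $\gamma$, and $(1)$ for the twist by $q^{\deg}$.

## §1. Lefschetz Numbers and $L$-Functions

We use the following standard facts on surface groups. An open subgroup $H$ is a $q_H$-extension of some type $(g_H,r_H)$, with inertia groups $I\cap\Delta_H$. Their $\Delta_H$-conjugacy classes form the set $S_H$ of *cusps*. Distinct inertia groups meet trivially, and each is its own normalizer in $\Delta$. There is an exact sequence
$$0\to\hat{\mathbb Z}^\Sigma(1)\to\hat{\mathbb Z}^\Sigma(1)^{S_H}\to\Delta_H^{\rm ab}\to T_H\to0,\tag{1.1}$$
with $T_H$ free of rank $2g_H$. We use the same notation for open subgroups of $\Delta$.

The element $\varphi_H$ acts on $T_H$ as a symplectic similitude with multiplier $q_H$. Indeed, after killing all cusps but one, the remaining boundary loop has class $-\sum a_i\wedge b_i$ in $\bigwedge^2T_H$, whichever cusp is kept.

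**Lemma 1.1 (Eigenvalues).** *The polynomial $P_H(t)=\det(1-t\varphi_H\mid T_H)$ lies in $\mathbb Z[t]$. Its inverse roots satisfy $1<|\alpha|<q_H$.*

*Proof.* Put $Q=q_H$. By (1.1),
$$n_j:=Q^j+1-\operatorname{tr}(\varphi_H^j\mid T_H)=\lambda(\Delta_H\langle\varphi_H^j\rangle)+\#\{\text{cusps fixed by }\varphi_H^j\}.$$
So the $n_j$ are non-negative integers, not all zero. Integrality of all the power sums gives $P_H\in\mathbb Z[t]$.

If a finite sum $\sum m_i\beta_i^j$ with $m_i\in\mathbb Z$ is non-negative for all $j\ge1$, then the $m_i$ belonging to the $\beta_i$ of largest modulus have non-negative sum. This follows from Dirichlet's approximation theorem. If $Q$ were an eigenvalue, then $1$ would be one too, and $-n_j$ would be the power sum of the remaining eigenvalues. There could then be none, so all $n_j$ would vanish. Passing to $\varphi_H^2$ excludes $-Q$ as well. Non-real eigenvalues occur in pairs, so the same principle gives $|\alpha|<Q$. Finally, $Q/\alpha$ is an eigenvalue whenever $\alpha$ is. ∎

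Choose $\ell\in\Sigma$ and identify $\bar{\mathbb Q}_\ell$ with $\mathbb C$. For a representation $\rho$ of $H$ with finite image, form the virtual module $\mathcal H(\rho)=H^1(\Delta_H,\rho(1))-H^0(\Delta_H,\rho(1))$, and put
$$L(\rho,t)=\det(1-t\varphi_H\mid\mathcal H(\rho)),\qquad\epsilon(\rho)=\det(-\varphi_H\mid\mathcal H(\rho)).$$
Thus $\epsilon(\rho)$ is the leading coefficient of $L(\rho,t)$ at infinity. Let $N\subset\ker\rho$ be open in $\Delta_H$ and normal in $H$. Averaging over $\Delta_H/N$ gives
$$\log L(\rho,t)=\sum_{j\ge1}\frac{t^j}{j\,[\Delta_H:N]}\sum_{\gamma\in\varphi_H^j\Delta_H/N}\lambda(N\langle\gamma\rangle)\operatorname{tr}\rho(\gamma).\tag{1.2}$$
Hence $L$ and $\epsilon$ are independent of $\ell$, and commute with Galois conjugation of $\rho$.

By (1.1) for $N$ and the pairing on $T_N$, the number $\epsilon(\rho)$ is a unit away from $q$, and $|\epsilon(\rho)|^2$ is a power of $q$. For a character $\chi$ ramified at $r(\chi)$ cusps,
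$$|\epsilon(\chi)|^2=q_H^{\,2g_H-2+r(\chi)}.\tag{1.3}$$

We also need an integral model. Let $G=\Delta_H/N$, and let $\chi$ be a character of $H$ of finite order. Put $\Lambda=\mathbb Z_\ell[\chi][G]$. Let $\delta\in\Delta_H$ act on $\Lambda$ by $x\mapsto\chi(\delta)\delta x$, and let $\varphi_H$ act by $x\mapsto q_H\chi(\varphi_H)\varphi_Hx\varphi_H^{-1}$. Since $\Delta_H$ is a free pro-$\Sigma$ group,
$$\Lambda\longrightarrow Z^1(\Delta_H,\Lambda)\tag{1.4}$$
is a complex of free right $\Lambda$-modules, with a semilinear action of $\varphi_H$. Suppose $\varphi_H^n$ centralizes $G$. Then the tensor product of (1.4) with a representation $V$ of $G$ computes $\mathcal H(\chi\otimes V)$ for the group $\Delta_H\langle\varphi_H^n\rangle$, where $\varphi_H^n$ acts trivially on $V$.

Call $H$ *split* if $g_H\ge2$, $r_H\ge4$, and $\varphi_H$ fixes every cusp. For split $H$ we write $g,r,S,Q$ for $g_H,r_H,S_H,q_H$.

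Let $A\subset H^{\rm ab}$ be the group of elements of integral degree, written additively and graded so that $\varphi_H\in A^1$. By (1.1) and Lemma 1.1, $A^0$ is finite. With $M=\hat{\mathbb Z}^\Sigma/(Q-1)$, written multiplicatively, there is a homomorphism
$$\iota=(\iota_s):M^S\to A^0$$
whose kernel is the diagonal. Let $\mathcal I$ be its image, and put $\bar A=A/\mathcal I$. Then $\#\bar A^0=h/\kappa_H$, where $h=P_H(1)=Q^gP_H(1/Q)>0$ and $\kappa_H$ is the $\Sigma'$-part of $h$.

For $s\in S$, let $\pi_s\in A^1$ be the class of an element normalizing an inertia group at $s$. For a character $\chi$ of $A$ of finite order, put $\chi_s=\chi\circ\iota_s$. The sequence (1.1) and the pairing on $T_N$ give
$$L(\chi,t)=L^*(\chi,t)\prod_{\chi_s=1}(1-\chi(\pi_s)t),\qquad L^*(\chi,t)=\epsilon^*(\chi)\,t^{2g-2+r(\chi)}L^*(\bar\chi,1/Qt),\tag{1.5}$$
where $\epsilon^*(\chi)=\epsilon(\chi)/\prod_{\chi_s=1}(-\chi(\pi_s))$. If $\chi|A^0\ne1$, then $L^*(\chi,t)$ is a polynomial whose coefficients are algebraic integers. Moreover
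$$L^*(1,t)=\frac{P_H(t)}{(1-t)(1-Qt)}=:\sum_dz_dt^d,\qquad\epsilon(1)=(-1)^rQ^{g-1}.$$

**Lemma 1.2 (Effective Divisors).** *Let $H$ be split.*

(i) *There are elements $\Theta_d=\sum_{a\in A^d}\Theta(a)[a]$, with $\Theta(a)\in\mathbb Z_{\ge0}$, such that $L(\chi,t)=\sum_d\chi(\Theta_d)t^d$ for all $\chi$. Coefficientwise,*
$$\Theta_1\Theta_{d-1}\le d\,\Theta_d.\tag{1.6}$$

(ii) *There is a unit $\epsilon\in\mathbb Z[1/q][A]$, homogeneous of degree $2g-2+r$, with $\chi(\epsilon)=\epsilon(\chi)$ for all $\chi$.*

*Proof.* By (1.2), $\Theta=\sum\Theta_d$ exists and has the form $\exp\sum R_j/j$, where the $R_j$ have non-negative rational coefficients. So $\Theta\ge0$ and $d\Theta_d=\sum_jR_j\Theta_{d-j}$, which gives (1.6). The coefficients of $\epsilon^{\pm1}$ are rational by Galois equivariance. Integrality at $\ell\in\Sigma$ follows by taking determinants in (1.4), with $G=A^0$. The other primes do not divide $\#A^0$, and there it follows by Fourier inversion. ∎

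**Lemma 1.3** (cf. [Higman]). *Let $C$ be a finite abelian $\Sigma$-group and $u\in\mathbb Z[1/q][C]$. If every $\chi(u)$ is an algebraic integer of modulus $1$, then $u=\pm[c]$ for some $c\in C$.*

*Proof.* By Fourier inversion the coefficients are integers. By Parseval's formula their squares have sum $1$. ∎

## §2. Locality of the Determinant

Let $H$ be open, let $\ell\in\Sigma$, and let $\Delta_H^\ell$ be the maximal pro-$\ell$ quotient of $\Delta_H$. An element of a quotient of $\Delta_H$ is *inertial* if it lies in the image of an inertia group.

**Lemma 2.1 (Characterization of Inertia).** *Suppose $\delta\in\Delta_H^\ell$ and $\gamma\in H$ satisfy $\gamma\delta\gamma^{-1}=\delta^u$, where $u\in\mathbb Z_\ell^\times$ has infinite order. Then $\delta$ is inertial.*

*Proof.* Suppose it is not.

*Step 1.* Closed subgroups of $\Delta_H^\ell$ are free, so no positive power of $\gamma$ acts by an inner automorphism. The image of $H$ in $\operatorname{Out}(\Delta_H^\ell)$ is procyclic and virtually pro-$\ell$, so $\gamma$ generates an open subgroup of it. Hence some $F\in H$ of positive integral degree normalizes $\langle\delta\rangle$. Write $F(\delta)=\delta^\alpha$.

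Choose an $H$-stable open subgroup $N\subset\Delta_H^\ell$ modulo which $\delta$ is not inertial. The inertia groups of $\langle\delta\rangle N$ map to proper subgroups of the cyclic $\ell$-group $\langle\delta\rangle N/N$. Replace $H$ by the group generated by $F$ and the preimage of $\langle\delta\rangle N$. Then $\delta$ is non-zero in $T_H/\ell$, so $\alpha$ is an eigenvalue of $F=\varphi_H$ on $T_H$. Replacing $F$ by a power, we may assume that it fixes a cusp and that $\alpha\equiv Q\equiv1\pmod\ell$, where $Q=q_H$.

Kill the other cusps. We obtain a free pro-$\ell$ group on generators $x_1,\dots,x_{2g}$, in which
$$F(\delta)=\delta^\alpha,\qquad F(\omega)=b\,\omega^Qb^{-1},\qquad\omega=\textstyle\prod[x_{2i-1},x_{2i}].$$

*Step 2.* For a character $\eta$ of this group, with $\eta(x_i)=1+t_i$, and a scalar $s$, consider the condition
$$c(\omega)=s\,c(\delta)\quad\text{for every $1$-cocycle $c$ with values in }\eta.$$
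A cocycle takes arbitrary values on the $x_i$, so this is a system of $2g$ equations in $\mathbb Z_\ell[[t_1,\dots,t_{2g},s]]$. The left sides have no constant term, and their linear terms are the $\pm t_i$, in some order. By the implicit function theorem, the solutions are parametrized by a unique character $\eta_s$ with values in $1+s\mathbb Z_\ell[[s]]$. Its linear term is non-zero modulo $\ell$, since $\delta\ne0$ in $T_H/\ell$.

Taking $c=\eta_s-1$ gives $\eta_s(\delta)=1$. Therefore $c(F\delta)=\alpha\,c(\delta)$ and $c(F\omega)=Q\eta_s(b)\,c(\omega)$ for every cocycle $c$. By uniqueness,
$$\eta_s\circ F=\eta_{sf(s)},\qquad f(s)=(Q/\alpha)\,\eta_s(b).$$

*Step 3.* By Lemma 1.1, an $F$-invariant character has finite order. If $f\equiv1\pmod\ell$, then $\eta_s\bmod\ell$ is $F$-invariant. It is then trivial, as $1+s\mathbb F_\ell[[s]]$ is torsion-free, and this contradicts Step 2.

So $f-1$ is non-zero modulo $\ell$, while $f(0)\equiv1$. By Weierstrass preparation, $f(s_0)=1$ for some $s_0$ in the maximal ideal of $\bar{\mathbb Z}_\ell$. Then $\eta_{s_0}$ is $F$-invariant, so $\alpha/Q=\eta_{s_0}(b)$ is a root of unity. This contradicts Lemma 1.1. ∎

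We next use the integral logarithm of Oliver and Taylor ([Oliver], Theorem 6.2). Let $\mathcal O$ be a finite unramified extension of $\mathbb Z_\ell$, let $G$ be a finite $\ell$-group, and let $\beta\in K_1(\mathcal O[G])$. Let $\log\beta$ be the $\mathcal O[1/\ell]$-linear combination of conjugacy classes whose trace on each representation $V$ is $\log_\ell\det(\beta\mid V)$. Put $\Phi(\sum a_gg)=\sum\operatorname{Frob}(a_g)g^\ell$. The theorem states that $(1-\Phi/\ell)\log\beta$ has coefficients in $\mathcal O$.

**Proposition 2.2 (Unramified Root Numbers).** *Let $H$ be open, and let $\eta$ be a character of $H$ of finite order, unramified at all cusps. Then $\epsilon(\eta)/q_H^{g_H-1}$ is a root of unity.*

*Proof.* This holds for $\eta=1$. It therefore suffices to show that $\epsilon(\chi\eta)/\epsilon(\chi)$ is a root of unity when $\chi$ has order prime to $\ell$ and $\eta$ is unramified of $\ell$-power order. If $\ell\notin\Sigma$, then $\eta$ is trivial on $\Delta_H$ and this is clear. Let $\ell\in\Sigma$ and $\mathcal O=\mathbb Z_\ell[\chi]$.

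Only finitely many primes of $\mathbb Q(\chi,\mu_{\ell^\infty})$ divide $q$. Choose a torsion-free open subgroup $\mathcal U$ of $\mathbb Z_\ell^\times=\operatorname{Gal}(\mathbb Q(\chi,\mu_{\ell^\infty})/\mathbb Q(\chi))$ which fixes all of them. It acts by $\delta\mapsto\delta^u$ on the profinite set $\mathcal X$ of $H$-orbits in $\Delta_H^\ell$.

Let $G$ be a finite $H$-equivariant quotient of $\Delta_H^\ell$, and let $\mathcal X_G$ be its set of $H$-orbits. Dividing the class of the matrix of $\varphi_H$ on the second term of (1.4) by that on the first gives $\beta_G\in K_1(\mathcal O[G])$. Let $m_G$ be the image of $\log\beta_G$ in $\mathcal O[1/\ell][\mathcal X_G]$. If the bases come from one set of generators of $\Delta_H$, these elements are compatible as $G$ varies. So the $(1-\Phi/\ell)m_G$ define an $\mathcal O$-valued measure $m$ on $\mathcal X$.

We show that $m$ is $\mathcal U$-invariant. Let $\varphi_H^n$ centralize $G$, and put $\beta'=\prod_{i<n}\varphi_H^i(\beta_G)$. Then $\log\beta'$ has image $n\,m_G$, and $\det(\beta'\mid V)=\pm\epsilon(\chi\otimes V)$. For $u\in\mathcal U$, the ratio
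$$\epsilon(\chi\otimes V^u)/\epsilon(\chi\otimes V)=\epsilon(\chi\otimes V)^u/\epsilon(\chi\otimes V)$$
is a unit whose conjugates all have modulus $1$; here the exponent denotes the Galois action. So it is a root of unity, and its logarithm vanishes. Thus $\log\beta'$ is invariant, and hence so is $m$.

By Lemma 2.1, $\mathcal U$ acts freely on the non-inertial part of $\mathcal X$. A compact open subset $C$ of this part is stable under an open subgroup of $\mathcal U$. By compactness, the orbits of this subgroup on the image of $C$ in $\mathcal X_G$ all have size divisible by any given $\ell^j$, once $G$ is large. So $m(C)\in\ell^j\mathcal O$ for all $j$, and $m(C)=0$.

Now take $G=\eta(\Delta_H)$, which kills inertia. Then $(1-\Phi/\ell)m_G$ is supported at the identity. The same holds for $m_G$, because $\Phi$ is nilpotent modulo elements supported at the identity. So the $\ell$-adic units $\epsilon(\chi\eta)$ and $\epsilon(\chi)$ have the same logarithm. ∎

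**Proposition 2.3 (Locality).** *Let $H$ be split. Let $\chi,\chi',\chi''$ be characters of $A$ of finite order such that no cusp is ramified for both $\chi'$ and $\chi''$. Then*
$$\epsilon(\chi\chi'\chi'')\,\epsilon(\chi)=\epsilon(\chi\chi')\,\epsilon(\chi\chi'').$$

*Proof.* Let $v$ be a valuation of $\bar{\mathbb Q}$ with $v(q)>0$. Let $N$ be open in $\Delta_H$ and normal in $H$. Choose a central element $\gamma$ of $H/N$ of positive integral degree. Decompose $H^1(N,\mathbb C(1))-H^0(N,\mathbb C(1))$ into generalized eigenspaces $\mathcal H_\alpha$ for $\gamma$, and put
$$\nu_N(\delta)=\sum_\alpha\frac{v(\alpha)}{v(q^{\deg\gamma})}\operatorname{tr}(\delta\mid\mathcal H_\alpha),\qquad\delta\in\Delta_H/N.$$
This is independent of $\gamma$. Taking invariants gives two properties.

(a) If $N'\subset N$, then $\nu_N(\delta)$ is the mean of $\nu_{N'}$ on the fibre over $\delta$.

(b) If $N\subset H'\subset H$ with $H'$ open, and $\xi$ is a character of $H'/N$, then $v(\epsilon(\xi))/v(q_{H'})$ is the mean of $\nu_N\xi$ on $\Delta_{H'}/N$.

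*Claim.* $\nu_N(\delta)=0$ if $\delta$ is not inertial.

No lift of $\delta$ to $\Delta_H$ commutes with an inertial element outside $N$. By compactness, this remains true modulo a small enough $N'$. Let $\mathcal F\subset\Delta_H/N'$ be the fibre over $\delta$. Let $C$ be a cyclic group generated by an element of $\mathcal F$, and let $C_0$ be generated by the inertial elements of $C$. Then $C_0\subset N/N'$, so $C\cap\mathcal F$ is a union of non-trivial cosets of $C_0$.

Let $H'$ be generated by the preimage of $C$ and an element of positive integral degree which is central in $H/N'$. The characters $\eta$ of $C/C_0$ extend to unramified characters of $H'$. By (b) and Proposition 2.2, the mean of $\nu_{N'}\eta$ on $C$ equals $g_{H'}-1$ for every $\eta$. Hence $\nu_{N'}$ has sum zero on each non-trivial coset of $C_0$, and so on $C\cap\mathcal F$. By induction on $\#C$, it has sum zero on the set of generators of $C$ which lie in $\mathcal F$. These sets partition $\mathcal F$, so (a) proves the claim.

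Take $\Delta_H/N=A^0$. By (b) and the claim, $v(\epsilon(\chi))$ is a sum of functions of the individual $\chi_s$. Together with (1.3), this shows that the ratio of the two sides in the proposition is an algebraic unit of modulus $1$. It depends only on the restrictions of the three characters to $A^0$.

Fix a partition $S=S'\sqcup S''$, and let $\chi'$ and $\chi''$ range over the characters ramified only in $S'$ and only in $S''$ respectively. By Lemmas 1.2 (ii) and 1.3, the ratio is, up to a constant sign, a character of the group of triples $(\chi,\chi',\chi'')$. It equals $1$ when $\chi'=1$ or $\chi''=1$, and hence always. ∎

In particular $\eta\mapsto\epsilon(\eta)/\epsilon(1)$ is multiplicative on unramified characters, and there is $w\in A^{2g-2+r}$ such that
$$\epsilon(\chi)=(-1)^rQ^{g-1}\chi(w)\,j\bigl((\chi_s)_s\bigr).\tag{2.1}$$
Here $j$ is the Fourier transform of an element of $\mathbb Z[1/q][\mathcal I]$, with value $1$ at the trivial character. The class $w$ is unique modulo $\mathcal I$.

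# Part II

Call an open subgroup $N\subset\Delta$ *good* if it is normal in $\Pi$, if $g_N\ge2$ and $r_N\ge4$, and if $\Delta/N$ acts faithfully on $S_N$ and has no abelian subgroup of index at most $60$.

Good subgroups form a basis of neighbourhoods of $1$. Indeed, for $N$ normal in $\Pi$, let $N^*$ be the kernel of the action of $\Delta$ on $S_N$. Then $S_{N^*}=S_N$. An element of all the $N^*$ normalizes every inertia group, so it is trivial. The other conditions hold for every small enough subgroup.

In §§3–5 we fix a good $N$, and write $g,r,S$ for its genus, number of cusps and set of cusps. Let $W\subset\Pi$ be the group of elements of integral degree. Fix $\gamma_0\in W$ of positive degree, central in $\Pi/N$ and fixing every element of $S$. Put $q_0=q^{\deg\gamma_0}$ and $H_n=N\langle\gamma_0^n\rangle$. The groups $H_n$ are split and normal in $\Pi$. With $Q=q_0^n$, Lemma 1.1 gives
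$$\lambda(H_n)\sim Q,\qquad z_d\sim Q^d,\qquad h\sim Q^g\qquad(n\to\infty).$$

If $n$ has no prime factor in $\Sigma'$, then $\kappa_{H_n}$ is bounded by a constant $\kappa_0$. This is because the valuation of $\alpha^n-1$ at a fixed prime not dividing $n$ is bounded, when $\alpha$ is not a root of unity.

## §3. Constructing the Constant Field

**Lemma 3.1 (Integrality of Jacobi Sums).** *Let $n$ be prime to $\Sigma'$. Let $\chi$ be a character of $H_n$ of finite order, ramified at some cusp, whose order on $N$ has no prime factor $\le\kappa_0$. Then $\epsilon(\chi)/Q^g$ is an algebraic integer.*

*Proof.* We work with $H_{nm}$, where $m$ is large and prime to $\Sigma'$. Put $\Theta^*=\Theta\prod_s(1-[\pi_s])^{-1}$, and for $a\in\bar A$ let $\Theta^*(a)$ be its total coefficient above $a$. By (1.5) and (2.1), the function
$$a\mapsto\Theta^*(a)-Q^m\,\Theta^*\bigl(w-\textstyle\sum\pi_s-a\bigr)$$
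on $\bar A^g$ has no non-trivial Fourier coefficient. So it is the constant $(z_g-Q^mz_{g-2})/\#\bar A^0=\kappa_{H_{nm}}$. For all but $O(Q^{m(g-1)})$ classes $a$, the second term vanishes and $\Theta^*$ agrees with $\Theta$ above $a$. Choose such a class.

Apply (1.5) to $\chi\eta$, with $\eta$ unramified, and compare the coefficients of degree $g-2+r(\chi)$. By (2.1), the $g$-th coefficient of $L^*(\bar\chi\bar\eta,t)$ remains an algebraic integer after multiplication by $(\epsilon(\chi)/Q^g)^m$. Fourier inversion in $\eta$ shows that
$$(\epsilon(\chi)/Q^g)^m\sum_{b\in A,\ b\mapsto a}\Theta(b)\,\bar\chi(b)$$
is integral at the primes dividing $q$.

Up to a root of unity, the last sum consists of between $1$ and $\kappa_0$ terms from $\chi(N)$. It is non-zero: otherwise, by Galois conjugation, the first $\kappa_0$ power sums of these terms would vanish, contrary to Newton's identities. There are only finitely many such sums, so their valuations are bounded. Let $m\to\infty$. ∎

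From now on $n$ is a large prime. The integer $(Q-1)/(q_0-1)$ is prime to $q_0-1$, and all its prime factors are $\equiv1\pmod n$. Let $B$ be the quotient of $M$ of this order. *We replace $A$ by its quotient by $\iota(\ker(M\to B)^S)$*, and $\Theta,\epsilon,w$ by their images. Thus $\mathcal I=B^S/B$.

**Proposition 3.2 (Gauss Sums).** *The integer $q$ is a prime power. There are a field $k$ with $Q$ elements, an isomorphism $k^\times/\mathbb F_{q_0}^\times\simeq B$, a non-trivial additive character $\psi$ of $k$, and a choice of $w$ such that*
$$\epsilon(\chi)=Q^{g-1}\chi(w)\prod_s\tau(\chi_s),\qquad\tau(x)=\sum_{t\in k^\times}\psi(t)x(t).$$

*Proof.* Write the dual group $\hat B$ additively, and number the cusps $1,\dots,r$. The function $j$ of (2.1) is defined on the tuples in $\hat B^r$ with sum zero. By Lemma 3.1, $Q$ divides its value at each non-zero tuple.

*Step 1: factorization.* Let $j_{st}(x)$ be the value of $j$ at the tuple with $x$ in place $s$ and $-x$ in place $t$. Consider the function equal to $j_{st}(x)/Q$ for $x\ne0$, and to $1$ for $x=0$. Since $\#B$ divides $Q-1$, it is the Fourier transform of an element of $\mathbb Z[1/q][B]$. By Lemma 1.3, it is $x\mapsto x(b_{st})$ for some $b_{st}\in B$. There is a unique choice of $w$ with $b_{sr}=1$ for all $s<r$. By uniqueness it is fixed by $\gamma_0$, so $j$ is invariant under multiplication by $q_0$.

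By Proposition 2.3, replacing the entries $(x,y)$ in places $s,t$ by $(x+y,0)$ divides $j$ by a factor $c_{st}(x,y)$ which does not depend on the other entries. For $s,t<r$ our normalization gives $c_{st}(0,y)=1$. Using a third place among the first $r-1$, we may therefore interchange $x$ and $-x$. This gives $b_{st}=b_{st}^{-1}$, so all $b_{st}=1$, as $\#B$ is odd.

It follows that moving any entry to an empty place does not change $j$. As $r\ge4$, the factor $c=c_{st}$ is independent of $s,t$ and is symmetric. Merging three entries in two ways shows that it is a $2$-cocycle. A symmetric $2$-cocycle with values in $\mathbb C^\times$ is a coboundary. Hence
$$j((x_s))=\prod_s(-\tau(x_s))$$
for a function $\tau$ with $\tau(0)=-1$. For $x\ne0$ we have $\tau(x)\tau(-x)=Q$. By (1.3), the function equal to $|\tau(x)|/\sqrt Q$ for $x\neq 0$, and to $1$ at $0$, is a homomorphism. So it is $1$.

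*Step 2: an algebra.* Put $c_0=q_0-1$. On $B\cup\{0\}$ take the probability measure with mass $1/Q$ at $0$ and $c_0/Q$ at each other point. Define a real function $u$ by $u(0)=c_0$ and $\sum_{b\in B}u(b)x(b)=\tau(x)$. Put $u_a(t)=u(at)$ for $a\in B$. Parseval's formula shows that $1$ and the $u_a$ form an orthogonal basis, with $\|u_a\|^2=c_0$. Therefore
$$u_au_b=c_0\delta_{ab}+\sum_cR(a,b,c)u_c,\qquad R(a,b,c)=\frac1Q\Bigl(c_0^2+\sum_{t\in B}u(at)u(bt)u(ct)\Bigr).$$

The Fourier transform of $R$ on $B^3/B$ is $Q-2$ at the origin. At any other $(x,y,z)$ with sum zero it is $\tau(x)\tau(y)\tau(z)/Q$. So $R$ is integral at the primes dividing $q$. It also has values in $\mathbb Z[1/q]$, by the description of $j$ after (2.1). Thus $R$ has integer values, and Fourier inversion gives
$$\sum_{B^3/B}R(R-1)=(q_0-2)(q_0-3),\qquad\sum_cR(1,1,c)=q_0-2.$$

Now $R$ is invariant under the $q_0$-th power map, whose non-trivial orbits have length $n$. Since $n$ is large, the first identity gives $R\in\{0,1\}$ off the diagonal, and $|R(1,1,1)|\le q_0$. The second then gives $R(1,1,c)=0$ for $c\ne1$, and $R(1,1,1)=q_0-2$.

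*Step 3: a projective space.* By Step 2, each $i_a=(1+u_a)/q_0$ is idempotent. For $a\ne b$, define the line
$$\overline{ab}=\{a,b\}\cup\{c:R(a,b,c)=1\}.$$
Then
$$q_0^2\,i_ai_b=1+\sum_{c\in\overline{ab}}u_c.$$
Evaluation at $0$ shows that a line has $q_0+1$ points. As $u_c\le c_0$, we get $i_ai_b\le i_c$ for $c\in\overline{ab}$. If $c,d$ are distinct points of $\overline{ab}$, then $i_ai_b\le i_ci_d$, and the two means agree. Hence $\overline{cd}=\overline{ab}$.

For four distinct points, the mean of $i_ai_bi_ci_d$ is $q_0^{-4}(1+c_0\#(\overline{ab}\cap\overline{cd}))$. So if $\overline{ab}$ meets $\overline{cd}$, then $\overline{ac}$ meets $\overline{bd}$.

Thus $B$ is a projective space of order $q_0$ and dimension $n-1\ge3$. Such a space is the projective space of a vector space over a division ring [Veblen-Young]. So $q_0$ is a prime power and $B\simeq\mathbb P(\mathbb F_{q_0}^n)$.

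The group $B$ acts simply transitively by collineations. Its order has only large prime factors, so the action lifts to a linear action on $\mathbb F_{q_0}^n$. This action is irreducible, so it spans a field $k$ with $Q$ elements, and $B=k^\times/\mathbb F_{q_0}^\times$.

The set $\{a:i_a(1)=1\}$ is a subspace. It is a hyperplane, because $i_1$ has mean $1/q_0$. Choose $\psi\ne1$ trivial on it. Then $u(b)=\sum_{t\in b}\psi(t)$ for $b\in B$, so $\tau$ is the Gauss sum. ∎

## §4. Constructing Linear Systems

Regard $\iota$ as a homomorphism on $(k^\times)^S$, and put $\mathbf 1=(1,\dots,1)\in k^S$. The integer
$$\kappa=h(Q-1)^{r-1}/\#A^0=\kappa_{H_n}(q_0-1)^{r-1}$$
is bounded independently of $n$. For $a\in A$ and $v\in k^S$, put $e(a)=\deg a+1-g$ and
$$\theta_a(v)=\sum_{t,m}\Theta\Bigl(a+\iota(t)-\sum m_s\pi_s\Bigr),\qquad\mu_a=\theta_a+\kappa\,1_{\{0\}}.$$
The sum is over $t\in(k^\times)^S$ and $m\in\mathbb Z_{\ge0}^S$, with $(t_s,m_s)=(v_s,0)$ when $v_s\ne0$, and $m_s>0$ when $v_s=0$. For an actual curve, $\mu_a(v)$ counts the sections of $\kappa$ rigidified line bundles which take the value $v$ at the cusps.

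We have $\mu_a(\mathbf 1)=\Theta(a)$, and
$$\mu_{a+\iota(t)}(v)=\mu_a(tv),\qquad\mu_{\gamma a}(\gamma v)=\mu_a(v).\tag{4.1}$$
Here $\gamma\in W/N$ acts on $A$ by conjugation, and acts semilinearly on $k^S$ by $(\gamma v)_{\gamma s}=v_s^{q^{\deg\gamma}}$. In particular $\mu_a$ is invariant under scalars. Write $\hat\phi(u)=\sum_v\phi(v)\psi(u\cdot v)$.

**Proposition 4.1 (Poisson Formula).** *We have $\hat\mu_a=Q^{e(a)}\mu_{w-a}$.*

*Proof.* Let $\phi=\prod\phi_s$ be a product function on $k^S$. We absorb the variable $t$ of (1.5) by allowing quasi-characters $\chi$ of $A$, and put $\chi^\vee=\chi^{-1}Q^{-\deg}$. With $x_s=\chi(\pi_s)$,
$$Z(\phi,\chi):=\sum_a\chi(a)\langle\theta_a,\phi\rangle=\chi(\Theta)\prod_sZ_s(\phi_s,\chi),$$
$$Z_s(\phi_s,\chi)=\sum_{t\in k^\times}\chi_s(t)^{-1}\Bigl(\phi_s(t)+\phi_s(0)\frac{x_s}{1-x_s}\Bigr).$$
If $\chi_s\ne1$, then $Z_s(\hat\phi_s,\chi^\vee)=\tau(\chi_s)Z_s(\phi_s,\chi)$. If $\chi_s=1$, the factor is instead $x_s^{-1}(1-x_s)/(1-1/Qx_s)$, as one checks on $1_k$ and $1_{\{0\}}$. So (1.5) and Proposition 3.2 give an identity of rational functions
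$$Z(\phi,\chi)=Q^{g-1}\chi(w)\,Z(\hat\phi,\chi^\vee).$$

Consequently $\langle\theta_a,\phi\rangle-Q^{e(a)-r}\langle\theta_{w-a},\hat\phi\rangle$ is the coefficient of $\chi(a)$ in the difference between the expansions of $Z(\phi,\cdot)$ at $0$ and at $\infty$. If $\chi|A^0\ne1$, then $Z$ has no pole in between. For $\chi=t^{\deg}$ its principal parts are
$$h(Q-1)^{r-1}\Bigl(-\frac{\phi(0)}{1-t}+\frac{Q^{1-g-r}\hat\phi(0)}{1-Qt}\Bigr).$$
So the coefficient is $-\kappa\phi(0)+\kappa Q^{e(a)-r}\hat\phi(0)$. This says that $\mu_a=Q^{e(a)-r}\hat\mu_{w-a}$. Since $e(w-a)=r-e(a)$, the proposition follows. ∎

**Lemma 4.2.** *Let $\mu,\mu':k^r\to\mathbb Z_{\ge0}$ be invariant under scalars, with $\hat\mu=Q^e\mu'$, $0<e<r$, and $\mu(0)=\mu'(0)=\kappa$. If $Q$ is large in terms of $r$ and $\kappa$, then*
$$\mu=\sum_{i=1}^\kappa1_{V_i},\qquad\mu'=\sum_{i=1}^\kappa1_{V_i^\perp}$$
*for subspaces $V_i$ of dimension $e$.*

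*Proof.* The total masses are $\kappa Q^e$ and $\kappa Q^{r-e}$, so we may assume $\kappa>0$. Let $v$ and $u$ be random vectors with laws proportional to $\mu$ and $\mu'$. For a fixed $v_0$, we have $\mu(v_0)/\kappa=\mathbb E\,\psi(u\cdot v_0)$. Averaging over scalars gives
$$\Pr(u\perp v_0)-\tfrac1{Q-1}\le\mu(v_0)/\kappa\le\Pr(u\perp v_0).$$
The same holds with the roles reversed. In particular $\mu,\mu'\le\kappa$, and $\Pr(v\perp u_0)\ge1/\kappa$ for each $u_0$ in the support of $\mu'$.

So $u$ is orthogonal to $e$ independent copies of $v$ with probability at least $\kappa^{-e}$. These copies are linearly dependent with probability at most $e/Q$. Hence there is a subspace $V$ of dimension $e$ with $\Pr(u\in V^\perp)\ge\kappa^{-e}/2$.

The lower bound now gives $\mu\ge1$ on $V$. So $\Pr(v\in V)\ge1/\kappa$, and $\mu'\ge1$ on $V^\perp$. Subtract $1_V$ and $1_{V^\perp}$, and use induction on $\kappa$. ∎

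Call $a$ *regular* if $0<e(a)<r$ and $\mu_a(0)=\mu_{w-a}(0)=\kappa$. The last equality means that $\mu_a$ has mass $\kappa Q^{e(a)}$, so regularity is preserved by $W$. The distinct subspaces given by Lemma 4.2 are the *sheets* of $a$. Every subspace contained in the support of $\mu_a$ lies in a sheet. The sheets of $w-a$ are the orthogonal complements of those of $a$.

A *random point* is an element $y\in A^1$ chosen with probability $\Theta(y)/\lambda(H_n)$. This law is $W$-invariant. We write *whp* for "with probability tending to $1$ as the prime $n$ tends to infinity".

By (1.6), $\mathbb E_y\,\theta_{a-y}\le\deg(a)\,\theta_a/\lambda(H_n)$. Hence $\operatorname{supp}\mu_{a-y}\subset\operatorname{supp}\mu_a$, and
$$\Pr\nolimits_y\bigl(\mu_{a-y}(v)\ne0\bigr)=O(1/Q)\qquad(a\text{ regular},\ v\ne0).\tag{4.2}$$

Call a pair $(a',a)$ of regular classes *matched* if each sheet of $a'$ lies in exactly one sheet of $a$, and each sheet of $a$ contains exactly one sheet of $a'$.

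**Lemma 4.3 (General Position).** *Let $0<e<r$ and $d=g-1+e$.*

(i) *A uniformly distributed $a\in A^d$ is regular whp.*

(ii) *If $j<e$ and $y_1,\dots,y_j$ are further independent random points, then $(a-\sum y_i,\,a)$ is matched whp.*

(iii) *A sum of $d$ independent random points is regular whp. It lies in a given regular coset of $\mathcal I$ with probability $O(Q^{-g})$.*

*Proof.* (i) The mean of $\theta_a(0)$ is $\kappa(Q-1)z_{d-r}/h=O(1/Q)$. The same holds for $w-a$.

(ii) By (i), all the $a_i=a-y_1-\dots-y_i$ are regular whp. A sheet $V_j$ of $a_j$ lies in a chain of sheets $V_j\subset\dots\subset V_0$. Suppose it also lies in a sheet $V'\ne V_0$ of $a$, and let $i$ be least with $V_i\subset V'$. Then $V_i=V_{i-1}\cap V'$. This is one of at most $\kappa^2$ non-zero spaces determined before $y_i$ is chosen, so the event has probability $O(1/Q)$ by (4.2). Applying this to the pair $(w-a,\,w-a_j)$ gives the other half of the assertion.

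(iii) Let $|\theta_a|$ be the mass of $\theta_a$. Its mean on $A^d$ is $\kappa(Q-1)z_d/h\sim\kappa Q^e$. It equals $\kappa(Q^e-1)$ for regular $a$. So by (i), the irregular classes contribute $o(Q^e)$ to the mean. By (1.6), $\Theta_1^d\le d!\,\Theta_d$. Hence the sum lies in $a+\mathcal I$ with probability $O(Q^{-g-e})|\theta_a|$. There are $O(Q^g)$ cosets, and both assertions follow. ∎

By (iii) and (4.1), any whp statement about matched pairs remains true when a uniform class is replaced by a sum of $g$ independent random points. We use this below without comment. We denote a family of points and its sum in $A$ by the same letter.

Let $E$ be a family of $g+1$ or $g+2$ independent random points, and let $y$ be a further one. Whp the line $k\mathbf 1$ is a sheet of each subfamily of size $g$. So whp $\mathbf 1$ lies in exactly one sheet $V(E)$ of $E$. Whp this sheet contains exactly one sheet $V(E,y)$ of $E-y$, and $\mathbf 1\notin V(E,y)$ by (4.2). For $v\in V(E)$ we define $f_E(v)(y)\in k$ by
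$$v-f_E(v)(y)\,\mathbf 1\in V(E,y).$$
For the exceptional $y$ we set it to $0$. Thus $f_E$ is a linear map from $V(E)$ to the functions of $y$.

**Lemma 4.4 (Addition and Multiplication).** *Let $\#E=g+1$, and let $y,z$ be further independent random points.*

(i) *Whp $V(E)\subset V(E+z)$, and $f_{E+z}(v)(y)=f_E(v)(y)$ for all $v\in V(E)$. Whp the planes belonging to the different subfamilies of $E+z$ of size $g+1$ are distinct.*

(ii) *There are a random family $E'$, distributed as $E$, and a random vector $t$, with $(E,E',t)$ independent of $(y,z)$, such that whp $t\in V(E)\setminus k\mathbf 1$, $\,tV(E'+z)=V(E+z)$, and*
$$f_{E+z}(tv)(y)=f_E(t)(y)\,f_{E'+z}(v)(y)\qquad(v\in V(E'+z)).$$

*Proof.* (i) The inclusion follows from the uniqueness of $V(E+z)$. The space $V(E,y)$ lies in a sheet $V'$ of $E+z-y$, and $V'$ lies in a sheet of $E+z$. Since $(E-y,E+z)$ is matched, that sheet is $V(E+z)$. So $V'=V(E+z,y)$, which gives the formula.

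For the last assertion, let $\#E_0=g$. A fixed non-zero vector of $V(E_0+z)^\perp$ lies in a sheet of $w-E_0-z'$ with probability $O(1/Q)$, by (4.2).

(ii) Let $(k^\times)^S$ act on pairs consisting of a regular class and a sheet, by $t(a,V)=(a+\iota(t),t^{-1}V)$. In degree $g+1$ there are $O(Q^g)$ orbits. Draw $E'$ afresh from the law of $E$, conditioned on the orbit of $(E,V(E))$. In the exceptional case put $E'=E$. Choose $t$ with $(E',V(E'))=t(E,V(E))$. Then $t\in V(E)$.

A given regular class is the sum of $E$ with probability $O(Q^{-g-1})$, because $\Theta\le\kappa$ there. Summing over the orbits, the sums of $E$ and $E'$ coincide with probability $o(1)$. So whp $t$ is not a scalar.

By (4.1) and the uniqueness of the sheets, $tV(E'+z)=V(E+z)$ and $tV(E'+z,y)=V(E+z,y)$. The functionals $v\mapsto f_{E+z}(tv)(y)$ and $v\mapsto f_{E'+z}(v)(y)$ therefore have the same kernel. Compare them at $v=\mathbf 1$. ∎

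**Lemma 4.5 (Separation).** *Let $1\ne\delta\in\Delta/N$ and $\#E=g+1$. Then whp $V(E,y)\ne V(E,\delta y)$.*

*Proof.* Let $\mathcal E$ be the set of regular $a\in A^g$ with $\Theta(a)>0$. It meets each coset of $\mathcal I$ in at most $\kappa$ elements, so $\#\mathcal E=O(Q^g)$.

Each coordinate hyperplane meets $V(E)$ in a line. So by (4.2), $V(E,y)$ is whp spanned by some $t\in(k^\times)^S$. If $V(E,y)=V(E,\delta y)$, then both $a=E-y+\iota(t)$ and $a+y-\delta y$ lie in $\mathcal E$. Put $\mathcal M\phi(a)=\mathbb E_y\,\phi(a+y-\delta y)$. By Lemma 4.3 (iii), it suffices to prove that $\langle\mathcal M1_{\mathcal E},1_{\mathcal E}\rangle=o(Q^g)$, for the counting measure.

Let $d=2g-1+r$. Then $\Theta$ is constant on $A^d$, because the $L$-polynomials have degree $d-1$. By (1.6), the law of a sum of $d$ random points is bounded by a constant multiple of the uniform law.

Choose $s$ with $\delta s\ne s$. The elements $(1-\delta)\iota_s(b)$, $b\in B$, are distinct and lie in $\mathcal I$. Therefore $\mathcal M^d1_{\mathcal E}=O(\kappa/\#B)=O(1/Q)$ pointwise. This function has mass $\#\mathcal E$, so its squared norm is $O(Q^{g-1})$. The operator $\mathcal M$ is a convolution, so Hölder's inequality on the Fourier side gives
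$$\langle\mathcal M1_{\mathcal E},1_{\mathcal E}\rangle\le\|\mathcal M^d1_{\mathcal E}\|^{1/d}\,\|1_{\mathcal E}\|^{2-1/d}=o(Q^g).\qquad∎$$

## §5. Constructing the Function Field

For each large prime $n$, draw independent random points $y_1,y_2,\dots$. Consider the symbols $\gamma y_i$, for $\gamma\in W/N$, and call $i$ the *index* of the symbol. A finite set of symbols is *admissible* if its indices are distinct. Its members are then independent random points. For each admissible $E$ of size $g+1$, draw $E'$ and $t$ as in Lemma 4.4 (ii).

Apply §4 to the admissible sets, and to the subsets of $E'+D$ where the disjoint union $E+D$ is admissible. This gives countably many conditions on the points drawn and on one more random point $y$. Let $p_m$ be the conditional probability, given the points drawn, that the $m$-th condition fails. The expectation of $\sum2^{-m}p_m$ tends to $0$. We can therefore fix the points, for each $n$, so that every $p_m$ tends to $0$.

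Fix a non-principal ultrafilter on the primes $n$. Let $\mathbf k$ be the ultraproduct of the fields $k$. It is infinite and perfect. Let $\mathcal R$ be the $\mathbf k$-algebra of sequences of functions $A^1\to k$, modulo the sequences for which the probability of a non-zero value tends to $0$ along the ultrafilter. This ring is von Neumann regular, so its maximal ideals have zero intersection. The group $W/N$ acts on it by
$$(\gamma f)(y)=f(\gamma^{-1}y)^{q^{\deg\gamma}}.$$

For $\#E=g+1$, let $\mathcal L(E)\subset\mathcal R$ be the image under $f_E$ of the ultraproduct of the spaces $V(E)$. For $\#D\ge g$, let $\mathcal L(D)$ be the sum of $\mathbf k$ and the $\mathcal L(E)$ with $E\subset D$. By (4.1), $\gamma\mathcal L(D)=\mathcal L(\gamma D)$. Below, the argument of $\mathcal L$ always has at least $g$ elements.

**Lemma 5.1.** *Let $D+D'$ be admissible.*

(i) *If $D_0\subset D$ and $\#D_0\ge g$, then $\mathcal L(D)$ is spanned by $\mathcal L(D_0)$ and the $\mathcal L(D_0+z)$, $z\in D\setminus D_0$. Moreover $\dim\mathcal L(D)/\mathcal L(D_0)\le\#(D\setminus D_0)$.*

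(ii) *$\mathcal L(D)\mathcal L(D')\subset\mathcal L(D+D')$.*

(iii) *If $\#E=g+1$, some element of $\mathcal L(E)$ is transcendental over $\mathbf k$ in every residue field of $\mathcal R$.*

*Proof.* (i) If $\#D=g+2$, Lemma 4.4 (i) shows that $\mathcal L(D)$ is the image of $f_D$, and is the sum of any two of the $\mathcal L(D-z)$.

In general we may assume $\#D_0=g$. Suppose $E\subset D$ has $g+1$ elements, two of which, $z$ and $z'$, lie outside $D_0$. Choose $b\in D_0\setminus E$. Then
$$\mathcal L(E)\subset\mathcal L(E+b-z)+\mathcal L(E+b-z').$$
Induction on $\#(E\setminus D_0)$ gives the first assertion. The second follows because $\dim\mathcal L(D_0+z)\le2$. The same proof applies to the sets $E'+D$.

(ii) We may assume that $D=E$ has $g+1$ elements. Then $\mathcal L(E)=\mathbf k+\mathbf kf$, with $f=f_E(t)$. By Lemma 4.4 (ii),
$$f\mathcal L(D')\subset\sum_{z\in D'}f\mathcal L(E'+z)\subset\sum_{z\in D'}\mathcal L(E+z).$$

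(iii) By (4.2), outside the exceptional set $f$ takes each value with probability $O(1/Q)$. So every non-zero polynomial in $f$ is a unit of $\mathcal R$. ∎

**Proposition 5.2.** *There is a function field $K$ in one variable, with constant field $\mathbf k$ and genus at most $g$, on which $W/N$ acts. An element $\gamma$ acts on $\mathbf k$ by the $q^{\deg\gamma}$-th power map, and $\Delta/N$ acts faithfully.*

*Proof.* *Step 1: dimensions.* Let $\mathfrak m$ be a maximal ideal of $\mathcal R$, and let $\rho_{\mathfrak m}(D)$ be the dimension of the image of $\mathcal L(D)$ in $\mathcal R/\mathfrak m$. By Lemma 5.1 (ii) and (iii), adding $g+1$ points to $D$ increases $\rho_{\mathfrak m}(D)$. So $\rho_{\mathfrak m}(D)\to\infty$ with $\#D$, uniformly in $\mathfrak m$.

By (i), one of these $g+1$ points already increases $\rho_{\mathfrak m}$. Hence there are arbitrarily large sets $D'$, avoiding any given finite set of indices, with
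$$\rho_{\mathfrak m}(D')=\dim\mathcal L(D')=\#D'+1-g.\tag{5.1}$$

*Step 2: non-zero elements of $\mathcal L(D)$ are units.* Let $f\in\mathcal L(D)\cap\mathfrak m$, and take $D'$ as in (5.1). The space $f\mathcal L(D')$ lies in $\mathcal L(D+D')\cap\mathfrak m$, which has dimension at most $\#D$. For large $D'$, Step 1 then forces $f$ to vanish in every residue field. So $f=0$.

*Step 3: the field.* Let $K$ be the set of quotients $f_1/f_2$, with $f_1,f_2$ in a common $\mathcal L(D)$ and $f_2\ne0$. It is stable under $W$.

If $f\in\mathcal L(D)$ and $D+D'$ is admissible, the space $\{x\in\mathcal L(D'):fx\in\mathcal L(D')\}$ has codimension at most $\#D$. So for large $D'$ we can rewrite $f_1/f_2$ as $f_1x/f_2x$, with both terms in $\mathcal L(D')$.

We may thus represent finitely many elements of $K$ using disjoint sets of indices, avoiding any given ones. By Lemma 5.1 (ii), $K$ is a field. Moreover these elements have a common denominator which lies, together with the numerators, in one such $\mathcal L(D')$.

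If $f\in K$ is algebraic over $\mathbf k$, it takes boundedly many values outside a negligible set. So $f-c$ is a non-unit for some $c\in\mathbf k$, and then $f=c$.

*Step 4: degree and genus.* Let $f\in\mathcal L(D)\setminus\mathbf k$, and let $b_1,\dots,b_m\in K$ be linearly independent over $\mathbf k(f)$. By Step 3 we may assume that they lie in $X=\mathcal L(D')$, with $D+D'$ admissible. Since $\dim(X+fX)/X\le\#D$, we have
$$m(j+1)\le\dim(X+fX+\dots+f^jX)\le\dim X+j\,\#D$$
for all $j$. Hence $[K:\mathbf k(f)]\le\#D$, and $K$ is a function field in one variable.

Take a large $D$ satisfying (5.1). Let $\mathfrak d$ be the least divisor of $K$ bounding the poles of $\mathcal L(D)$. As $\mathbf k$ is infinite, $\mathfrak d$ is the polar divisor of a single element. So $\deg\mathfrak d\le\#D$. Also $\deg\mathfrak d\ge\dim\mathcal L(D)-1$, which is large. The Riemann–Roch theorem for $K$ gives
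$$\#D+1-g\le\deg\mathfrak d+1-g_K,$$
so $g_K\le g$.

Finally, Lemma 4.5 shows that every $\delta\ne1$ in $\Delta/N$ moves the non-constant elements of $\mathcal L(E)$. ∎

## §6. The Main Theorems

In this section $(g,r)$ is again the type of $\Pi$.

**Lemma 6.1 (Descent).** *Let $\Pi$ be positive and $N$ good. There are a proper, smooth, geometrically connected curve $X_N$ over $\mathbb F_q$ and a degree-preserving surjection $\rho_N$ from the absolute Galois group of its function field onto $\Pi/N$, such that*
$$2g(X_N)-2+\sum_{x\in X_N(\bar{\mathbb F}_q)}(1-1/e_x)<2g-2+r,$$
*where the $e_x$ are the ramification indices of $\rho_N$.*

*Proof.* Take $K$ as in Proposition 5.2. Extend the action of $W/N$ to $K\bar{\mathbf k}$, using the same power maps on $\bar{\mathbf k}$. Let $C$ be the corresponding proper smooth curve. A group of order prime to the characteristic which acts faithfully on a curve of genus at most $1$ has an abelian subgroup of index at most $60$. So $C$ has genus at least $2$.

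The element $\gamma_0$ acts on each $H^0(C,\omega^{\otimes j})$ by a bijection which is semilinear for the $q_0$-th power map. By Lang's theorem, its invariants form an $\mathbb F_{q_0}$-structure. So the canonical ring descends, and $C$ descends to a curve $C_0$ over $\mathbb F_{q_0}$.

The finite group $\Pi/H_1$ acts faithfully on $C_0$, and it acts on the constants through the degree. Let $X_N$ be the quotient. Then $C_0\otimes\bar{\mathbb F}_q\to X_N$ has Galois group $\Pi/N$. By the Hurwitz formula, the left side of the inequality is
$$\frac{2g(C)-2}{[\Delta:N]}\le\frac{2g_N-2}{[\Delta:N]}<2g-2+r.\qquad∎$$

*Proof of Theorem B.* The group $\Pi_U$ is positive, by the Lefschetz trace formula and Poincaré duality. Conversely, let $\Pi$ be positive. Then $q$ is a prime power by Proposition 3.2.

Let $N$ run through a cofinal sequence of good subgroups. By Lemma 6.1, the genus of $X_N$ and the degree of the branch locus are bounded. There are finitely many such pairs over $\mathbb F_q$, so we may assume that they equal a fixed pair $(X,D)$. The group $\Pi_{X\setminus D}$ is topologically finitely generated. So a subsequence of the $\rho_N$ converges to a degree-preserving surjection $\rho:\Pi_{X\setminus D}\to\Pi$.

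Let $D'\subset D$ be the locus where $\rho$ is ramified, and put $U=X\setminus D'$. Since $\Delta$ is torsion-free, $e_x\to\infty$ for $x\in D'$. Hence
$$2g(X)-1+\deg D'\le2g-1+r=\operatorname{rank}\Delta.$$

Suppose $D'$ is empty. As $\Delta$ is free, $H^1(\Delta,\mathbb F_\ell)$ is an isotropic subspace of $H^1(X_{\bar{\mathbb F}_q},\mathbb F_\ell)$. Then $2g(X)-1\le\operatorname{rank}\Delta\le g(X)$, contrary to $\operatorname{rank}\Delta\ge2$.

So $U$ is affine, and $\Delta_U$ is a free pro-$\Sigma$ group of rank at most $\operatorname{rank}\Delta$. The surjection $\Delta_U\to\Delta$ is therefore bijective, and $\Pi_U\simeq\Pi$.

It remains to compare the two systems of inertia groups. By (1.1) and Lemma 1.1, for either system the $\Delta/N$-module $\mathbb Q_\ell[S_N]/\mathbb Q_\ell$ is the part of $N^{\rm ab}\otimes\mathbb Q_\ell$ on which an element of degree $1$ has eigenvalues of modulus $q$. So the two permutation characters agree for every $N$. Thus the inertial elements agree modulo every $N$, and hence in $\Delta$. The inertia groups are the centralizers of the non-trivial inertial elements, so they agree too. In particular $U$ has type $(g,r)$. ∎

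*Proof of Theorem C.* Given $K$, take a decreasing sequence of affine hyperbolic open subsets of its curve with no closed point in common. Their groups satisfy (i) and (ii).

Conversely, write $\Pi_i=\Pi_{U_i}$ by Theorem B. By (i), $\Pi_i$ is also the group of a curve obtained from $U_{i+1}$ by filling in some cusps. This curve is hyperbolic, as its geometric group is non-abelian. By Theorem A it is isomorphic to $U_i$, compatibly with the groups. So the transition maps come from open immersions $U_{i+1}\subset U_i$ of curves with a common function field $K$. By (ii), every closed point is eventually removed. Hence $\varprojlim\Pi_i=G_K^{(\Sigma)}$. ∎
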